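\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\normalsize\bf GLOBAL UNIQUENESS OF POISEUILLE FLOW AT LARGE FLUX AMONG AXIALLY SYMMETRIC FLOWS IN A PERIODIC PIPE WITH NAVIER SLIP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stationary, axially symmetric, axially periodic solutions of the Navier--Stokes equations in a circular pipe with the Navier-slip boundary condition. For every friction constant $0<\alpha<\infty$ and every period, we prove that the Poiseuille flow is the only such solution once the flux is large enough. Nothing is assumed about the size of the solution, the sign of its axial velocity or the shape of its streamlines. The flux threshold is polynomial in $\alpha$ and in the period, so the slip length may tend to zero like a power of the Reynolds number. This proves the periodic, large-flux case of a conjecture of Li, Pan and Yang for all finite friction constants.

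The proof combines a quantitative Prandtl--Batchelor theorem with a new inequality for recirculation regions. Up to a small error, the main stream can supply these regions with only half of the energy that the resulting extra wall friction consumes.

\medskip
\noindent{\sc Keywords:} stationary Navier--Stokes equations, Poiseuille flow, Navier slip, large flux, flow reversal, Prandtl--Batchelor theory.

\noindent{\sc Mathematics Subject Classification 2020:} 35Q30, 76D05, 35B53.
\end{abstract}

\section{Introduction}

We consider the stationary Navier--Stokes equations
\begin{equation}\label{NS}
u\cdot\nabla u+\nabla p=\Delta u,\qquad \dv u=0
\end{equation}
in the pipe $\D=\Sigma\times\mathbb R$, where $\Sigma$ is the unit disc. On the wall we impose the Navier-slip condition
\begin{equation}\label{NB}
u\cdot n=0,\qquad 2(\mathbb Su\cdot n)_\tau+\alpha u_\tau=0 .
\end{equation}
Here $\mathbb Su$ is the symmetric gradient, $n$ is the outer normal, and $\tau$ denotes the tangential part. The number $\alpha$ is the friction constant and $1/\alpha$ is the slip length. The case $\alpha=\infty$ is the no-slip condition.

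In cylindrical coordinates $(r,\theta,z)$, a solution $u=u_re_r+u_\theta e_\theta+u_ze_z$ is \emph{axially symmetric} if its three components do not depend on $\theta$. Condition \eqref{NB} becomes
\begin{equation}\label{BC}
u_r=0,\qquad \partial_ru_z+\alpha u_z=0,\qquad \partial_ru_\theta-\frac{u_\theta}{r}+\alpha u_\theta=0\qquad\text{at }r=1 .
\end{equation}
The flux $\Phi=\int_\Sigma u_z\,dx_1dx_2$ is the same through all cross sections. For each $\Phi$ there is the Poiseuille flow
\begin{equation}\label{P}
U=\frac{2\Phi}{\pi(\alpha+4)}\,(\alpha+2-\alpha r^2)\,e_z,\qquad P=-\frac{8\alpha\Phi}{\pi(\alpha+4)}\,z .
\end{equation}

Whether a straight pipe carries other stationary flows is a central question in Leray's problem. Amick \cite{A77} and Ladyzhenskaya and Solonnikov \cite{LS} solved that problem for small flux. For large flux, the solutions constructed in \cite{LS} have limits at infinity that are flows in a straight pipe, and a uniqueness theorem is needed to identify them.

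Li, Pan and Yang \cite{LPY} classified the periodic solutions, and the $W^{1,\infty}$ axially symmetric solutions of zero flux, when $\alpha=0$. Their Conjecture 1.6 asserts that for $0<\alpha\le\infty$ and any flux, \eqref{P} is the only smooth axially symmetric solution in $W^{1,\infty}$. The results towards this conjecture in the literature are of three kinds.
\begin{itemize}
\item \emph{Small flux.} Uniqueness holds without symmetry if $|\Phi|$ is below a threshold \cite{LPY2,LLZ}. Li and Wu \cite{LW} recently obtained the sufficient conditions $|\Phi|\le2\pi\sqrt{40/7}$ and $|\Phi|<\sqrt2\,\pi^2(\alpha+4)/\alpha$.
\item \emph{Solutions close to $U$.} Wang and Xie \cite{WX1,WX2,WX3} proved local uniqueness for every flux. In the $2\pi$-periodic pipe with large flux, their result covers axially symmetric solutions with $\|u-U\|_{H^{3/2}}\le\Phi^{1/64}$, uniformly in $\alpha$. Note that $U$ itself has size $\Phi$. For plane channels see \cite{GGKRS}.
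\item \emph{No flow reversal.} For $\alpha=\infty$ and any flux, Sha, Wang and Xie \cite{SWX} proved that a bounded axially symmetric solution with $u_z\ge0$ is the Hagen--Poiseuille flow.
\end{itemize}
These results leave the following question open, even in a periodic pipe.

\smallskip
\emph{At large Reynolds number, can a stationary axially symmetric flow separate from the wall and sustain a train of eddies?}

\smallskip
We show that it cannot, however large the finite friction constant is. Throughout, ``smooth'' means smooth up to the wall, and ``$L$-periodic'' means that the velocity has period $L$ in $z$. The pressure need not be periodic.

\begin{theorem}\label{main}
There are absolute constants $C_0,N_0>0$ with the following property. Let $0<\alpha<\infty$, $L>0$ and
\begin{equation}\label{large}
|\Phi|\ge C_0\big[(1+\alpha)(1+L)\big]^{N_0}.
\end{equation}
If $(u,p)$ is a smooth, axially symmetric, $L$-periodic solution of \eqref{NS}--\eqref{NB} with flux $\Phi$, then $u=U$ and $p-P$ is constant.
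\end{theorem}

\begin{remark}
Swirl, reverse flow and closed streamlines are all allowed, and no bound on $u$ in terms of $\Phi$ is assumed. For large $|\Phi|$, condition \eqref{large} holds whenever $\alpha,L\le|\Phi|^{1/(3N_0)}$. The theorem therefore includes regimes in which the slip length tends to zero, the period tends to infinity, and $U/\Phi$ tends to the no-slip profile.
\end{remark}

\begin{remark}
Theorem \ref{main} does not settle the whole conjecture of \cite{LPY}. It does not cover non-periodic solutions, the endpoint $\alpha=\infty$, or intermediate fluxes. We have not tried to optimize $N_0$.
\end{remark}

Our second result is used to prove the first. For an axially symmetric periodic solution put
\begin{equation}\label{defs}
\Omega=\frac{\partial_zu_r-\partial_ru_z}{r},\qquad \psi(r,z)=\int_r^1s\,u_z(s,z)\,ds .
\end{equation}
The stream function $\psi$ vanishes on the wall and equals $\Phi/2\pi$ on the axis. Since $\nabla p$ is periodic, there is a unique number $c$ such that $p+2cz$ is periodic. Define the reduced head pressure
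\[
K=p+2cz+\tfrac12|u|^2-c\psi ,
\]
and fix the additive constant in $p$ so that $K$ has mean zero on the wall. For the Poiseuille flow, $\Omega\equiv c$ and $K\equiv0$.

\begin{theorem}\label{PB}
There are absolute constants $C,N>0$ with the following property. Let $1\le\alpha<\infty$, $L\ge1$, $\Phi\ge4$, and let $u$ be a smooth, axially symmetric, $L$-periodic solution of \eqref{NS}--\eqref{NB} with flux $\Phi$. Then $M:=\|\Omega\|_\infty\ge\Phi/4$ and
\[
\|K-(\Omega-c)\psi\|_\infty\le C(\alpha L)^NM^{5/6}\|\Omega-c\|_\infty .
\]
Moreover, for $0<\eta<\Phi/(2\pi M)$,
\[
|\Omega-c|\le C(\alpha L)^N\eta^{-5}M^{-1/6}\|\Omega-c\|_\infty
\]
on the connected component of $\{\psi>\eta M\}$ that contains the axis.
\end{theorem}

This is a quantitative form of the Prandtl--Batchelor principle \cite{B}, with no hypothesis on the streamlines. The closest earlier result is that of Gui, Xie and Xu \cite{GXX}. They classified the classical planar Euler flows that are inviscid limits in a periodic strip, also without assuming nested streamlines. In our problem an inviscid limit need not be classical a priori: it could contain eddies attached to the wall, with jumps of vorticity across their boundaries. Theorem \ref{PB} does not exclude such eddies, and excluding them is the main step of this paper.

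The mechanism is as follows. Let $a$ and $\sigma^2$ be the mean and the variance of the slip velocity on the wall. Call the component in Theorem \ref{PB} the core, and its complement the recirculation region. The balance of axial momentum gives $c=\alpha a$. The energy balance shows that the excess friction $\alpha\sigma^2$ is at most $c$ times the circulation of the recirculation region, up to a small error. We then use the balance of \emph{radial} momentum and an exact identity in the core to bound this circulation by $\sigma^2/(2a)$. Thus $\alpha\sigma^2\le\frac12\alpha\sigma^2$ up to a small error. The solution is therefore close to $U$, and a second use of Theorem \ref{PB} shows that it equals $U$.

Several tools are borrowed. The function $K-(\Omega-c)\psi$ is an axially symmetric version of the function that Amick \cite{A88} introduced for planar exterior flows and studied along level curves of the vorticity; see also \cite{KPR}. We view the equation for $\Omega$ in five dimensions, as in \cite{KNSS}. A square root of the stream function is used in \cite{SWX} as a multiplier for the vorticity equation. A similar square root appears in Section \ref{Srec}, where it is applied instead to the definition of the vorticity, and only in the core.

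\smallskip
\noindent\emph{Notation.} We write $\D_L=\Sigma\times(\mathbb R/L\mathbb Z)$ and $Q=[0,1]\times(\mathbb R/L\mathbb Z)$, and identify axially symmetric sets and functions with their counterparts on $Q$. The symbols $\int$ and $\|\cdot\|_s$ refer to $\D_L$, while $\iint$ refers to the measure $dr\,dz$ on $Q$. We set
\[
\overline f(r)=\frac1L\int_0^Lf(r,z)\,dz,\qquad \av f=\int_0^1\overline f(r)\,r\,dr .
\]
When $\alpha,L\ge1$, the notation $A\lesssim B$ means $A\le C(\alpha L)^NB$ with absolute constants $C,N$, and $O(B)$ is a quantity whose modulus is $\lesssim B$.

Section 2 proves Theorem \ref{main}, using Theorem \ref{PB} in its last two subsections. Section 3 proves Theorem \ref{PB} and relies only on Sections \ref{Sswirl}--\ref{Sbounds}. The linear estimates we need are collected in the Appendix.

\section{Proof of Theorem \ref{main}}

After a reflection in $z$ we may assume $\Phi>0$. Replacing $L$ by a multiple lying in $[1,1+L]$, we may assume $L\ge1$. Since we shall rescale the solution, we work with a general viscosity $\nu>0$:
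\begin{equation}\label{NSnu}
u\cdot\nabla u+\nabla q-2\nu c\,e_z=\nu\Delta u,\qquad \dv u=0 ,
\end{equation}
together with \eqref{BC}. Here $q=p+2\nu cz$ is periodic. It is also axially symmetric, because $\partial_\theta q$ is independent of $\theta$. In this notation $K=q+\frac12|u|^2-c\psi$ and $\overline K(1)=0$.

\subsection{Vanishing of the swirl}\label{Sswirl}

\begin{lemma}
We have $u_\theta\equiv0$.
\end{lemma}

\begin{proof}
Put $b=u_re_r+u_ze_z$. The smooth function $\xi=u_\theta/r$ satisfies
\[
\dv(r^2\xi b)=\nu\dv(r^2\nabla\xi),\qquad \partial_r\xi+\alpha\xi=0\ \text{ at }r=1 .
\]
Test this equation with $s(\xi)=\xi(\xi^2+\delta^2)^{-1/2}$, where $\delta>0$. Since $\xi^2s'(\xi)\le\delta$,
\begin{align*}
\nu\int r^2s'(\xi)|\nabla\xi|^2+\nu\alpha\int_{\partial\D_L}\xi s(\xi)
&=\int r^2s'(\xi)\,\xi\,b\cdot\nabla\xi\\
&\le\nu\int r^2s'(\xi)|\nabla\xi|^2+\frac{\delta}{4\nu}\int|b|^2 .
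\end{align*}
Letting $\delta\to0$ gives $\xi=0$ on the wall. Hence $\Gamma=ru_\theta$ vanishes at $r=0$ and at $r=1$. It solves $b\cdot\nabla\Gamma=\nu(\Delta-\frac2r\partial_r)\Gamma$ for $0<r<1$, so $\Gamma\equiv0$ by the strong maximum principle.
\end{proof}

\subsection{Balance laws}

We now have $\curl u=r\Omega e_\theta$, $\partial_r\psi=-ru_z$ and $\partial_z\psi=ru_r$. Introduce
\begin{gather*}
w(z)=u_z(1,z),\qquad a=\overline w,\qquad \sigma^2=\overline{(w-a)^2},\qquad \psi_0=\psi(0,z)=\av{u_z},\\
W=\Omega-c,\qquad m=\|W\|_\infty .
\end{gather*}
By \eqref{BC}, $\Omega=\alpha w$ on the wall. Since $u\times\curl u=\Omega\nabla\psi$ and $\curl(re_\theta)=2e_z$, equation \eqref{NSnu} can be written as
\begin{equation}\label{Bern}
\nabla K=W\nabla\psi+R,
\end{equation}
where
\begin{equation}\label{R}
R=-\nu\curl(rWe_\theta)=\nu r\,\partial_zW\,e_r-\nu(r\,\partial_rW+2W)\,e_z .
\end{equation}

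\begin{lemma}
The following identities hold:
\begin{gather}
c=\alpha a,\qquad \overline W(0)=0,\qquad 2\psi_0=a+\av{r^2\Omega},\label{axial}\\
\av{r^2\Omega W}+\alpha\sigma^2=0,\label{energy}\\
\overline q(0)-\overline q(1)=\int_0^1\overline{u_r^2}\,\frac{dr}{r}\ge0 .\label{radial}
\end{gather}
\end{lemma}

\begin{proof}
Applying $\av\cdot$ to the axial component of \eqref{NSnu} gives $-\nu c=\nu\,\partial_r\overline{u_z}(1)=-\nu\alpha a$. On the axis, \eqref{Bern} gives $\partial_zK=-2\nu W$, so $\overline W(0)=0$. Next,
\[
\av{r^2\Omega}=-\int_0^1r^2\partial_r\overline{u_z}\,dr=2\psi_0-a .
\]
This proves \eqref{axial}. In particular $W=\alpha(w-a)$ on the wall.

Since $u\cdot\nabla\psi=0$ and $\av{u\cdot\nabla K}=0$, we have $\av{u\cdot R}=0$. Integration by parts gives
\[
0=\av{u\cdot\curl(rWe_\theta)}=\av{r^2\Omega W}+\alpha\,\overline{w(w-a)},
\]
which is \eqref{energy}.

Finally, the radial component of \eqref{NSnu} is
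\[
\frac1r\partial_r(ru_r^2)+\partial_z(u_ru_z)+\partial_rq=\nu r\,\partial_z\Omega .
\]
Average it in $z$ and integrate over $0<r<1$. Since $u_r=0$ at both endpoints, \eqref{radial} follows.
\end{proof}

The vorticity equation is
\begin{equation}\label{vort}
u\cdot\nabla W=\nu\Big(\Delta+\frac2r\partial_r\Big)W ,
\end{equation}
and $\Omega$ solves the same equation. These functions are smooth and even in $r$. If we set $r=|y|$ with $y\in\mathbb R^4$, then $\Delta+\frac2r\partial_r$ is the Laplacian in $(y,z)\in\mathbb R^5$, and the drift has modulus $|u|$. The strong maximum principle and interior elliptic estimates therefore apply across the axis. In particular
\begin{equation}\label{max}
\|\Omega\|_\infty=\alpha\sup|w|,\qquad m=\alpha\sup|w-a| .
\end{equation}

\subsection{Bounds for the velocity}\label{Sbounds}

Put
\[
v=u-\Big(a+\frac c2(1-r^2)\Big)e_z .
\]
Then $\curl v=rWe_\theta$, and $v=(w-a)e_z$ on the wall. If $v=0$, then $c=\alpha a$ and the value of the flux show that $u$ is the Poiseuille flow.

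\begin{lemma}\label{Lv}
If $\alpha\le1$, then $v=0$. If $\alpha\ge1$, then
\begin{equation}\label{v}
\|v\|_\infty\lesssim\|W\|_4,\qquad \|v\|_{W^{1,6}}+\|v\|_{C^{1/2}}\lesssim m .
\end{equation}
\end{lemma}

\begin{proof}
The mean of $v_z$ over a cross section is the constant $\beta=2\psi_0-a-c/4$. By \eqref{axial}, $\beta=\av{r^2W}$. Define the smooth field
\[
A=A_\theta e_\theta,\qquad A_\theta=\frac1r\int_0^rs\,\big(v_z(s,z)-\beta\big)\,ds .
\]
It vanishes on the wall and satisfies $\dv A=0$ and $v=\curl A+\beta e_z$. Hence $-\Delta A=rWe_\theta$. By Lemma \ref{Lapp}(i), $\|v\|_{W^{1,s}}\le CL\|W\|_s$ for $s=4,6$. Morrey's inequality now gives \eqref{v}.

Comparing the component of $A$ in any fixed direction with $\pm m(1-r^2)/4$, we find $|A_\theta|\le m(1-r^2)/4$. So on the wall $|w-a-\beta|=|\partial_rA_\theta|\le m/2$. Also $|\beta|\le m/4$. By \eqref{max}, $m\le\frac34\alpha m$. If $\alpha\le1$ this forces $m=0$, and then $v=0$.
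\end{proof}

From now on $\alpha\ge1$. For the original solution, whose viscosity is $1$, put $M=\|\Omega\|_\infty$. By \eqref{axial} and \eqref{max},
\[
\frac\Phi\pi\le\Big(\frac1\alpha+\frac14\Big)M,\qquad\text{so}\qquad M\ge\frac\Phi4 .
\]
We replace $(u,p)$ by $(u/M,p/M^2)$ and keep the same notation for all rescaled quantities, except that $\Phi$ remains the original flux. Assuming $\Phi\ge4$, we obtain a solution of \eqref{NSnu} and \eqref{BC} with
\begin{equation}\label{norm}
\|\Omega\|_\infty=1,\qquad |c|\le1,\qquad m\le2,\qquad 0<\psi_0<1,\qquad \nu=\frac1M\le\frac4\Phi\le1 .
\end{equation}
Since $u_r=v_r$ vanishes on the wall, \eqref{v} gives
\begin{equation}\label{u}
|u|+|\psi|+|\nabla\psi|\lesssim1,\qquad |u_r|\lesssim(1-r)^{1/2}.
\end{equation}

\begin{lemma}\label{Llow}
We have $a,c,\psi_0\gtrsim1$ and $m\lesssim\sigma$.
\end{lemma}

\begin{proof}
Let $f$ be an $L$-periodic function whose $C^{1/2}$ seminorm is at most $B\sup|f|$, with $B\ge1$. Then $|f|\ge\frac12\sup|f|$ on an interval of length $(2B)^{-2}$, and so
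\[
\sup|f|^2\le16B^2L\,\overline{f^2}.
\]
By \eqref{max} and \eqref{v}, this applies to $w-a$ and to $w$ with $B\lesssim1$. It gives $m\lesssim\sigma$ and $\overline{w^2}\gtrsim1$. By \eqref{energy} and \eqref{axial},
\[
\alpha\overline{w^2}=\alpha\sigma^2+ca\le c\av{r^2\Omega}+ca=2c\psi_0 .
\]
Thus $c\psi_0\gtrsim1$. The lower bounds follow from \eqref{norm} and $a=c/\alpha$.
\end{proof}

For $0<\eta<\psi_0$, let $\cO_\eta$ be the component of $\{\psi>\eta\}$ that contains the axis. In the rescaled variables, the two estimates of Theorem \ref{PB} read
\begin{align}
|K-W\psi|&\lesssim\nu^{1/6}m\qquad\quad\ \ \text{in }\D_L,\label{PB1}\\
|W|&\lesssim\eta^{-5}\nu^{1/6}m\qquad\text{in }\cO_\eta .\label{PB2}
\end{align}

\subsection{Energy supply of the recirculation region}\label{Srec}

We say that $\nu$ is \emph{small} if $\nu\le C^{-1}(\alpha L)^{-N}$ for suitable absolute constants $C,N$. We shall impose three such conditions. By \eqref{norm}, they all follow from \eqref{large} once $C_0$ and $N_0$ are large enough.

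By Sard's theorem, choose a regular value $\eta\in[\nu^{1/36},2\nu^{1/36}]$ of $\psi$. For small $\nu$ we have $\eta<\psi_0$ by Lemma \ref{Llow}. Put
\[
\cO=\cO_\eta,\qquad \cE=\D_L\setminus\cO .
\]
The set $\cE$ contains all eddies attached to the wall. At this stage we know nothing about its size or topology. From \eqref{PB1} and \eqref{PB2},
\begin{equation}\label{core}
|W|+|K|\lesssim\eta m\qquad\text{in }\cO .
\end{equation}

The function $\phi=(\psi-\eta)\one_\cO$ is nonnegative and Lipschitz, vanishes near the wall, and has gradient $\one_\cO\nabla\psi$. Integrating $\partial_r\phi=-ru_z\one_\cO$ gives
\begin{equation}\label{fluxes}
\av{\one_\cO u_z}=\psi_0-\eta,\qquad \av{\one_\cE u_z}=\eta .
\end{equation}
The next two lemmas give opposite bounds for $\av{\one_\cE\Omega}$, which is the circulation of $\cE$ per unit length.

\begin{lemma}\label{Lsupply}
We have $\alpha\sigma^2\le c\av{\one_\cE\Omega}+O(\eta)$.
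\end{lemma}

\begin{proof}
By \eqref{energy} and \eqref{core},
\begin{equation}\label{e1}
\alpha\sigma^2=c\av{\one_\cE r^2\Omega}-\av{\one_\cE r^2\Omega^2}-\av{\one_\cO r^2\Omega W}
\le c\av{\one_\cE r^2\Omega}+O(\eta).
\end{equation}
To remove the weight $r^2$, we use the identity
\[
\partial_r\Big(\frac{1-r^2}{r}\partial_r\psi\Big)+\partial_z\Big(\frac{1-r^2}{r}\partial_z\psi\Big)=r(1-r^2)\Omega+2ru_z .
\]
Viewed in $Q$, the set $\cE$ stays away from the axis. Its boundary consists of the wall, where $1-r^2=0$, and of finitely many smooth closed curves that form $\partial\cO$. On these curves the outer normal of $\cE$ is $\nabla\psi/|\nabla\psi|$. The planar divergence theorem and \eqref{fluxes} give
\[
\av{\one_\cE(1-r^2)\Omega}+2\eta=\frac1L\int_{\partial\cO}\frac{1-r^2}{r}|\nabla\psi|\,ds\ge0 .
\]
Since $0<c\le1$, this and \eqref{e1} prove the lemma.
\end{proof}

\begin{lemma}\label{Lcirc}
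We have $a\av{\one_\cE\Omega}\le\frac12\sigma^2+O(\eta)$.
\end{lemma}

\begin{proof}
Put
\[
V=\sqrt{a^2+2c\phi},\qquad V_0=\sqrt{a^2+2c(\psi_0-\eta)},\qquad u_0(z)=u_z(0,z).
\]
The function $V$ is Lipschitz and $0<a\le V\lesssim1$. It equals $a$ on $\cE$ and $V_0$ on the axis. In $\cO$ we have $\partial_rV=-cru_z/V$ and $\partial_zV=cru_r/V$. Integration by parts on $Q$ gives
\[
\av{V\Omega}=\frac1L\iint V(\partial_zu_r-\partial_ru_z)=V_0\overline{u_0}-a^2-c\av{\one_\cO\frac{|u|^2}{V}} .
\]
On the other hand,
\[
\av{V\Omega}=a\av{\one_\cE\Omega}+c\av{\one_\cO V}+\av{\one_\cO VW},
\]
and $2c\av{\one_\cO u_z}=V_0^2-a^2$ by \eqref{fluxes}. Combining these three relations, we obtain the exact identity
\begin{equation}\label{key}
a\av{\one_\cE\Omega}+c\av{\one_\cO\frac{|u-Ve_z|^2}{V}}=V_0(\overline{u_0}-V_0)-\av{\one_\cO VW}.
\end{equation}
The second term on the left is nonnegative, and the last term on the right is $O(\eta)$ by \eqref{core}. Since $2V_0u_0\le V_0^2+u_0^2$,
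\begin{equation}\label{e2}
a\av{\one_\cE\Omega}\le\tfrac12\big(\overline{u_0^2}-V_0^2\big)+O(\eta).
\end{equation}

It remains to bound the speed on the axis. Averaging the definition of $K$ on the axis and on the wall gives
\[
\overline K(0)=\overline q(0)+\tfrac12\overline{u_0^2}-c\psi_0,\qquad
0=\overline K(1)=\overline q(1)+\tfrac12(a^2+\sigma^2).
\]
By \eqref{radial}, $\overline q(0)\ge\overline q(1)$. Hence
\[
\overline{u_0^2}\le a^2+\sigma^2+2c\psi_0+2\overline K(0)=V_0^2+\sigma^2+2c\eta+2\overline K(0).
\]
The axis lies in $\cO$, so $\overline K(0)=O(\eta)$ by \eqref{core}. Inserting this in \eqref{e2} finishes the proof.
\end{proof}

\subsection{End of the proof}

Since $c=\alpha a$, Lemmas \ref{Lsupply} and \ref{Lcirc} give
\[
\alpha\sigma^2\le\tfrac12\alpha\sigma^2+O(\eta).
\]
Thus $\sigma\lesssim\eta^{1/2}$. By Lemmas \ref{Lv} and \ref{Llow},
\[
\|v\|_\infty\lesssim m\lesssim\eta^{1/2}.
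\]
Because $a\gtrsim1$ and $c>0$, it follows for small $\nu$ that
\[
u_z\ge a-\|v\|_\infty\ge a/2\qquad\text{in }\D_L .
\]
So $\psi$ is strictly decreasing in $r$, and $\cO$ is the whole set $\{\psi>\eta\}$. Moreover $\psi\ge a(1-r^2)/4$, so the volume of $\cE$ is at most $4\pi L\eta/a\lesssim\eta$.

We now use that \eqref{core} is linear in $m$. By \eqref{max}, \eqref{v} and \eqref{core},
\[
m\le\alpha\|v\|_\infty\lesssim\|W\|_{L^4(\cO)}+\|W\|_{L^4(\cE)}\lesssim(\eta+\eta^{1/4})\,m .
\]
For small $\nu$ this gives $m\le m/2$. Hence $m=0$ and $v=0$, so the original solution is $U$. Equation \eqref{NS} then gives $\nabla p=\nabla P$. \qed

\section{Proof of Theorem \ref{PB}}

The bound $M\ge\Phi/4$ was obtained in Section \ref{Sbounds}. We keep the normalization \eqref{norm} and prove \eqref{PB1} and \eqref{PB2}. If $m=0$, then $K\equiv0$ by \eqref{Bern} and there is nothing to prove. So let $m>0$, and put
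\[
\varepsilon=\nu^{1/6},\qquad d=\tfrac12\nu^{2/3}.
\]

\subsection{Smallness of the viscous term}

\begin{lemma}\label{Lvisc}
We have
\begin{gather}
\|R\|_2\lesssim\nu^{2/3}m,\qquad \|\nabla K\|_6\lesssim m,\qquad \|R\|_4\lesssim\varepsilon m,\label{Rest}\\
J:=\iint|R|\,|\nabla W|\lesssim\varepsilon^2m^2 .\label{J}
\end{gather}
\end{lemma}

\begin{proof}
We extend the wall values of $W$ into a layer of width $d$ by setting
\[
G=\alpha v_z\Big(1-\frac{1-r}{d}\Big)_+ .
\]
Then $G=W$ on the wall. By \eqref{v} and \eqref{u},
\[
\|G\|_{H^1}^2\lesssim\frac{m^2}{d},\qquad
\|u\cdot\nabla G\|_1\lesssim\int_{\{r>1-d\}}\Big(|\nabla v|+\frac md|u_r|\Big)\lesssim md^{1/2}.
\]
Testing \eqref{vort} with $W-G$ gives
\begin{align*}
\nu\|\nabla W\|_2^2={}&\nu\int\Big(\nabla W\cdot\nabla G-\frac2rG\,\partial_rW\Big)-\int W\,u\cdot\nabla G\\
&+2\pi\nu\int_0^L\big(W(1,z)^2-W(0,z)^2\big)\,dz .
\end{align*}
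Since $r\ge\frac12$ on the support of $G$, Young's inequality gives $\nu\|\nabla W\|_2^2\lesssim(\nu/d+d^{1/2})m^2$. That is,
\begin{equation}\label{ens}
\|\nabla W\|_2\lesssim\nu^{-1/3}m .
\end{equation}
By \eqref{R}, $|R|\le\nu(r|\nabla W|+2m)$. This proves the first estimate in \eqref{Rest}.

Next put $R_0=-\nu\alpha\curl(rv_ze_\theta)$, so that $\|R_0\|_6\lesssim m$ by \eqref{v}. The difference $R-R_0$ is the curl of a smooth field vanishing on the wall. It is therefore orthogonal to gradients, and \eqref{Bern} gives
\[
\int\nabla K\cdot\nabla\zeta=\int(W\nabla\psi+R_0)\cdot\nabla\zeta\qquad\text{for all }\zeta\in C^\infty(\overline{\D_L}).
\]
Lemma \ref{Lapp}(ii) yields $\|\nabla K\|_6\lesssim m$. By \eqref{Bern} again, $\|R\|_6\lesssim m$. Hence
\[
\|R\|_4\le\|R\|_2^{1/4}\|R\|_6^{3/4}\lesssim\varepsilon m .
\]

The measure in \eqref{J} has no factor $r$, so the axis needs separate treatment. Apply the interior gradient estimate to \eqref{vort} on five-dimensional balls of radius $\nu/(2+2\|u\|_\infty)$. It gives $|\nabla W|\lesssim m/\nu$ for $r<\frac12$. We use this bound for $r<d$, and \eqref{ens} with the Cauchy--Schwarz inequality for $r>d$:
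\[
\iint|\nabla W|\lesssim\frac{md}{\nu}+d^{-1/2}\|\nabla W\|_2\lesssim\nu^{-2/3}m .
\]
Therefore $J\le\nu\iint r|\nabla W|^2+2\nu m\iint|\nabla W|\lesssim\nu^{1/3}m^2$.
\end{proof}

\subsection{The head pressure on the wall}

\begin{lemma}\label{Lwall}
On the wall, $|K|\lesssim\varepsilon^2m$.
\end{lemma}

\begin{proof}
Let $1-d<r<1$. By \eqref{Rest} and Morrey's inequality, $|K(1,z)-K(r,z)|\lesssim md^{1/2}$. By \eqref{Bern} and \eqref{u},
\[
|\partial_zK(r,z)|\le m|u_r|+|R|\lesssim md^{1/2}+|R| .
\]
So for $z_1,z_2\in[0,L]$,
\[
|K(1,z_1)-K(1,z_2)|\lesssim md^{1/2}+\int_0^L|R(r,z)|\,dz .
\]
After averaging over $r\in(1-d,1)$, the right side is $\lesssim md^{1/2}+d^{-1/2}\|R\|_2\lesssim\nu^{1/3}m$. The lemma follows because $\overline K(1)=0$.
\end{proof}

\subsection{Level curves of the vorticity}

We carry the estimate of Lemma \ref{Lwall} into the pipe along level curves of $W$. Call $t$ \emph{regular} if it is a regular value of $W$ on $Q$ and of the restriction of $W$ to $\partial Q$. Almost every $t$ is regular. For such $t$, the set $\{W=t\}$ is a finite union, possibly empty, of disjoint smooth closed curves and arcs. The closed curves avoid $\partial Q$, and the arcs meet $\partial Q$ exactly at their endpoints.

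\begin{lemma}\label{Llevel}
If $t$ is regular, every component of $\{W=t\}\subset Q$ meets the wall.
\end{lemma}

\begin{proof}
Suppose that a component $\gamma$ does not. Then $\gamma$ is a closed curve or an arc with both ends on $\{r=0\}$. In either case the map $(r,z)\mapsto re^{2\pi iz/L}$ sends it to a Jordan curve in the open unit disc. Let $T$ be the nonempty open set of points with $r>0$ that are mapped inside this curve. The set $\overline T\setminus\gamma$ is relatively open in $Q$ and does not meet the wall.

If $\max_{\overline T}W>t$, all maximum points lie in $\overline T\setminus\gamma$. By the strong maximum principle for \eqref{vort}, which is valid on the axis as well, they form an open and closed subset of $Q$. This is impossible, so $W\le t$ on $T$. In the same way $W\ge t$ on $T$. Thus $W=t$ on an open set, which contradicts the regularity of $t$.
\end{proof}

\begin{proof}[Proof of \eqref{PB1}]
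The coarea formula on $Q$ gives
\[
\int_{\mathbb R}\Big(\int_{\{W=t\}}|R|\,ds\Big)dt=J .
\]
By \eqref{J}, for each $j\in\mathbb Z$ we can choose a regular $t_j\in(j\varepsilon m,(j+1)\varepsilon m)$ such that
\[
\int_{\{W=t_j\}}|R|\,ds\le\frac{2J}{\varepsilon m}\lesssim\varepsilon m .
\]
Put $f_j=K-t_j\psi$. By \eqref{Bern},
\begin{equation}\label{fj}
\nabla f_j=(W-t_j)\nabla\psi+R .
\end{equation}
On $\{W=t_j\}$ the right side equals $R$. Each component of this set reaches the wall, where $f_j=K$. Integrating along the component and using Lemma \ref{Lwall}, we get $|f_j|\lesssim\varepsilon m$ on $\{W=t_j\}$.

Also $|f_j-f_{j+1}|\le2\varepsilon m|\psi|$. Hence there is a number $\delta\lesssim\varepsilon m$, independent of $j$, such that
\[
|f_j|\le\delta\qquad\text{on }\{W=t_j\}\cup\{W=t_{j+1}\}\cup\{r=1\}.
\]
Define $h_j=(|f_j|-\delta)_+$ on $\{t_j<W<t_{j+1}\}$ and $h_j=0$ elsewhere. This function is Lipschitz on $\overline{\D_L}$ and vanishes on the wall. By \eqref{fj},
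\[
|\nabla h_j|\le2\varepsilon m|\nabla\psi|+|R|\qquad\text{almost everywhere.}
\]
Lemma \ref{Lapp}(iii) and \eqref{Rest} give $\|h_j\|_\infty\le C\|\nabla h_j\|_4\lesssim\varepsilon m$. Consequently
\[
|K-W\psi|\le|f_j|+2\varepsilon m|\psi|\lesssim\varepsilon m\qquad\text{on }\{t_j\le W\le t_{j+1}\}.
\]
These sets cover $\D_L$ and the constants do not depend on $j$. This proves \eqref{PB1}.
\end{proof}

\subsection{End of the proof}

Let $0<\eta<\psi_0$, and put $\lambda=K/\psi$ on $\{\psi>\eta/2\}$. By \eqref{Bern},
\[
\nabla\lambda=\frac{W\psi-K}{\psi^2}\nabla\psi+\frac R\psi .
\]
Thus \eqref{PB1} and \eqref{Rest} give
\begin{equation}\label{lam}
|\lambda-W|\lesssim\frac{\varepsilon m}{\eta},\qquad
\|\nabla\lambda\|_{L^4(\{\psi>\eta/2\})}\lesssim\frac{\varepsilon m}{\eta^2}.
\end{equation}

Extend $\psi$ by zero to $\mathbb R^2\times(\mathbb R/L\mathbb Z)$. The extension has Lipschitz constant at most $B=1+\|u\|_\infty\lesssim1$. Tile this space by closed cubes of side $\rho\in[\frac{\eta}{8B},\frac{\eta}{4B}]$, with $L/\rho$ an integer. Every cube that meets $\cO_\eta$ lies in $\{\psi>\eta/2\}\subset\D_L$. There are therefore at most $\pi L\rho^{-3}\lesssim\eta^{-3}$ such cubes.

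By Morrey's inequality and \eqref{lam}, the oscillation of $\lambda$ on each of them is $\lesssim\varepsilon m\eta^{-2}$. Since $\cO_\eta$ is connected, any two of these cubes are joined by a chain of distinct such cubes in which consecutive ones intersect. Using \eqref{lam} once more, we obtain
\[
\sup_{\cO_\eta}W-\inf_{\cO_\eta}W\lesssim\varepsilon m\eta^{-5}.
\]
By \eqref{axial}, $W$ vanishes at some point of the axis, and the axis lies in $\cO_\eta$. This proves \eqref{PB2}. Undoing the rescaling gives Theorem \ref{PB}. \qed

\appendix
\section{Appendix: linear estimates in the periodic pipe}

The following estimates are standard. We record them to make the dependence on the period explicit.

\begin{lemma}\label{Lapp}
Let $L\ge1$. There is an absolute constant $C$ such that the following hold.
\begin{itemize}
\item[(i)] If $f\in C^\infty(\overline{\D_L})$ vanishes on the wall and $s\in\{4,6\}$, then $\|f\|_{W^{2,s}}\le CL\|\Delta f\|_s$.
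\item[(ii)] If $f$ and $F$ are smooth on $\overline{\D_L}$ and $\int(\nabla f-F)\cdot\nabla\zeta=0$ for all $\zeta\in C^\infty(\overline{\D_L})$, then $\|\nabla f\|_6\le CL\|F\|_6$.
\item[(iii)] We have $\|f\|_\infty\le C\|f\|_{W^{1,4}}$ and $[f]_{C^{1/2}}\le CL\|\nabla f\|_6$. If $f\in W^{1,4}(\D_L)$ vanishes on the wall, then $\|f\|_\infty\le C\|\nabla f\|_4$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend all functions periodically, and put $Z_j=\Sigma\times(j,j+1)$ and $Z_j^*=\Sigma\times(j-1,j+2)$. Part (iii) follows from Morrey's inequality on the congruent convex sets $Z_j$.

For (i), the local $W^{2,s}$ estimates \cite[Theorems 9.11 and 9.13]{GT} give
\[
\|f\|_{W^{2,s}(Z_j)}\le C\big(\|\Delta f\|_{L^s(Z_j^*)}+\|f\|_{H^1(Z_j^*)}\big).
\]
The Poincar\'e inequality on $\Sigma$ gives $\|f\|_{H^1}\le C\|\Delta f\|_2\le CL^{1/2}\|\Delta f\|_s$. Now sum the $s$-th powers over $0\le j<L$.

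For (ii), we use the $L^6$ theory of the weak Neumann problem \cite{SS}: on a smooth bounded domain,
\[
\|\nabla g\|_{L^6}\le C\sup\Big\{\int\nabla g\cdot\nabla\zeta:\ \|\nabla\zeta\|_{L^{6/5}}\le1\Big\}.
\]
Apply this on a fixed smooth domain between $\Sigma\times(j-\frac12,j+\frac32)$ and $Z_j^*$. Take $g=\chi(f-f_*)$, where $f_*$ is the mean of $f$ on $Z_j^*$ and $\chi(z)$ is a cut-off supported in $(j-\frac12,j+\frac32)$ and equal to $1$ on $[j,j+1]$. The equation for $f$ and the embeddings $H^1\subset L^6$ and $W^{1,6/5}\subset L^2$ give
\[
\|\nabla f\|_{L^6(Z_j)}\le C\big(\|F\|_{L^6(Z_j^*)}+\|\nabla f\|_{L^2(Z_j^*)}\big).
\]
Testing with $\zeta=f$ gives $\|\nabla f\|_2\le\|F\|_2\le CL^{1/3}\|F\|_6$. Summing as before proves (ii).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{A77} C. J. Amick, Steady solutions of the Navier--Stokes equations in unbounded channels and pipes. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 4 (1977), 473--513.

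\bibitem{A88} C. J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane. \emph{Acta Math.} 161 (1988), 71--130.

\bibitem{B} G. K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number. \emph{J. Fluid Mech.} 1 (1956), 177--190.

\bibitem{GGKRS} G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren and G. Sperone, On the uniqueness and structural stability of Couette--Poiseuille flow in a channel for arbitrary values of the flux. arXiv:2602.16460.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed. Springer, 1983.

\bibitem{GXX} C. Gui, C. Xie and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit. arXiv:2601.08647.

\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin and V. \v Sver\'ak, Liouville theorems for the Navier--Stokes equations and applications. \emph{Acta Math.} 203 (2009), 83--105.

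\bibitem{KPR} M. Korobkov, K. Pileckas and R. Russo, On convergence of arbitrary D-solution of steady Navier--Stokes system in 2D exterior domains. arXiv:1802.04656.

\bibitem{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, Determination of the solutions of boundary value problems for stationary Stokes and Navier--Stokes equations having an unbounded Dirichlet integral. \emph{Zap. Nauchn. Sem. LOMI} 96 (1980), 117--160.

\bibitem{LLZ} Z. Li, N. Liu and T. Zhou, A refined uniqueness result of Leray's problem in an infinite-long pipe with the Navier-slip boundary. \emph{J. Differential Equations} 461 (2026), 114108.

\bibitem{LPY} Z. Li, X. Pan and J. Yang, Characterization of smooth solutions to the Navier--Stokes equations in a pipe with two types of slip boundary conditions. arXiv:2110.02445.

\bibitem{LPY2} Z. Li, X. Pan and J. Yang, On Leray's problem in an infinite-long pipe with the Navier-slip boundary condition. arXiv:2204.10578.

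\bibitem{LW} Z. Li and Z. Wu, Refined critical flux bounds for Leray's problem in a pipe with the Navier-slip boundary. arXiv:2611.16668.

\bibitem{SWX} K. Sha, Y. Wang and C. Xie, Rigidity of Hagen--Poiseuille flows in a straight pipe. arXiv:2612.01767.

\bibitem{SS} C. G. Simader and H. Sohr, A new approach to the Helmholtz decomposition and the Neumann problem in $L^q$-spaces for bounded and exterior domains. In \emph{Mathematical Problems Relating to the Navier--Stokes Equation}, World Scientific, 1992, 1--35.

\bibitem{WX1} Y. Wang and C. Xie, Uniform structural stability of Hagen--Poiseuille flows in a pipe. arXiv:1911.00749.

\bibitem{WX2} Y. Wang and C. Xie, Uniqueness and uniform structural stability of Poiseuille flows in a periodic pipe with Navier boundary conditions. arXiv:2111.07111.

\bibitem{WX3} Y. Wang and C. Xie, Uniqueness and uniform structural stability of Poiseuille flows in an infinitely long pipe with Navier boundary conditions. arXiv:2111.08200.

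\end{thebibliography}

\end{document}
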